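\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{property}{Property}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Zero}{\operatorname{Zero}}
\newcommand{\dx}{\frac{\partial}{\partial x}}
\newcommand{\dy}{\frac{\partial}{\partial y}}

\title[Complete vector fields with a zero or a periodic trajectory]
{Complete holomorphic vector fields on $\mathbb{C}^2$ with a zero or a periodic trajectory}
\author{Claude}
\date{Autonomous unpublished manuscript}

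\begin{document}

\begin{abstract}
We classify the complete holomorphic vector fields on $\C^2$ having an isolated zero whose quotient of eigenvalues is not a negative irrational number, or a trajectory of type $\C^\ast$ whose multiplier is not an irrational rotation. No algebraicity, growth or properness is assumed. All these fields belong to Suzuki's list. In particular such a zero is the only isolated one, and an attracting zero attracts the whole plane. The classification fails for negative irrational quotients.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\noindent Let $M$ be a connected Stein surface and $X\not\equiv0$ a holomorphic vector field on $M$. We assume that $X$ is \emph{complete}, so that it generates a holomorphic action $(t,z)\mapsto\varphi_t(z)$ of $(\C,+)$. The orbit of a point outside the zero set $\Zero(X)$ is a \emph{trajectory}. Since $M$ contains no compact curves, the isotropy group of a trajectory $C$ is either trivial or of the form $\tau\Z$, $\tau\neq0$. In the second case $C$ is \emph{of type $\C^\ast$}, $\tau$ is its \emph{period}, and
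$$q=\det D\varphi_\tau(z),\qquad z\in C,$$
is its \emph{multiplier}. It does not depend on $z$, and it is the derivative of the holonomy of $C$. We say that $C$ is \emph{hyperbolic} if $|q|\neq1$, \emph{parabolic} if $q$ is a root of unity and the holonomy has infinite order, and \emph{irrationally neutral} if $|q|=1$ and $q$ is not a root of unity.

Let $p$ be a zero of $X$ at which the eigenvalues $\lambda,\mu$ of $DX(p)$ are both nonzero. It is \emph{of Poincar\'e type} if $\mu/\lambda$ is not a negative real number, and it is an \emph{irrational saddle} if $\mu/\lambda$ is a negative irrational number.

The main problem of the subject is to describe the complete vector fields on $\C^2$ up to holomorphic automorphism.

\subsection{Suzuki's list}
M.~Suzuki \cite[Th\'eor\`emes 2 et 4]{Suzuki1} solved this problem for flows of polynomial automorphisms, and for \emph{proper} flows, those for which the closure of every trajectory is an analytic curve. He found the following fields:

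\smallskip
\noindent $1)$ $\displaystyle [a(x)y+b(x)]\dy$, with $a,b$ entire;

\smallskip
\noindent $2)$ $\displaystyle \lambda x\dx+\mu y\dy$, with $\lambda,\mu\in\C$;

\smallskip
\noindent $3)$ $\displaystyle \lambda x\dx+(\lambda my+x^m)\dy$, with $\lambda\in\C^\ast$, $m\in\N$;

\smallskip
\noindent $4)$ $\displaystyle a(x^my^n)\Big\{nx\dx-my\dy\Big\}$, with $a$ entire and $m,n\geq1$ coprime;

\smallskip
\noindent $5)$ $\displaystyle \frac{a(x^m(x^\ell y+b(x))^n)}{x^\ell}\Big\{nx^{\ell+1}\dx-[(m+n\ell)x^\ell y+mb(x)+nxb'(x)]\dy\Big\}$,

\smallskip
\noindent with $m,n\geq 1$ coprime, $\ell\geq1$, $b$ a polynomial of degree $<\ell$, $b(0)\neq0$, and $a$ an entire function vanishing at $0$ to order at least $\ell/m$.

\smallskip
We say that $X$ is \emph{in Suzuki's list} if an automorphism of $\C^2$ takes it to one of these forms. This happens in particular when the trajectories of type $\C^\ast$ fill an open set, since there is then a meromorphic first integral and the flow is proper (\cite[Th\'eor\`eme II]{Suzuki2}, \cite{Suzuki3}; \emph{see} also \cite[\S1.1 and \S2.1]{Bustinduy2}).

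\subsection{Later results}
M.~Brunella \cite{Brunella} classified the complete polynomial vector fields on $\C^2$, and A.~Bustinduy \cite{Bustinduy2} showed that a complete field which is a transcendental multiple of a polynomial one is in Suzuki's list. Further results in this direction are in \cite{BG,KKL}. All of them rest on the birational geometry of a foliation of a projective surface, a tool that is not available when the foliation itself is transcendental.

In the transcendental case even the zeros are poorly understood. A complete polynomial field on $\C^2$ has at most one isolated zero \cite{Bustinduy1}, but we know of no bound for holomorphic fields. J.~Rebelo \cite[Lemma 6.1]{Rebelo} proved that both eigenvalues are nonzero at an isolated zero of a complete field on a Stein surface, and A.~Guillot \cite{Guillot} extended this to singular surfaces. When the linear part is diagonalizable and $\mu/\lambda$ is a positive rational number the flow is periodic, and global linearization theorems are due to Sc\'ardua \cite{Scardua} and to Ito, Sc\'ardua and Yamagishi \cite{ISY} (\emph{see} also \cite{CMS}). For the other zeros of Poincar\'e type the field is in normal form on the basin of attraction, which is a copy of $\C^2$. The difficulty is that the basin might be a Fatou--Bieberbach domain, as happens for automorphisms \cite{RR}. Recent linearization results \cite{CG} take global attraction as a hypothesis.

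\subsection{Statement of the theorems}
We show that a single zero, or a single trajectory, determines the whole vector field.

\begin{theorem}\label{main}
Let $X$ be a complete holomorphic vector field on $\C^2$. Suppose that one of the following conditions holds.
\begin{enumerate}
\item[(a)] $X$ has a zero which is isolated or has a nonzero eigenvalue, and which is not an irrational saddle.
\item[(b)] $X$ has a trajectory of type $\C^\ast$ which is not irrationally neutral.
\end{enumerate}
Then $X$ is in Suzuki's list.
\end{theorem}

\begin{corollary}\label{zeros}
If a complete holomorphic vector field on $\C^2$ has an isolated zero which is not an irrational saddle, then it has no other isolated zero, and it is conjugate to a field of the form $2)$, $3)$ or $4)$.
\end{corollary}

Theorem~\ref{main} is deduced from the next result, in which the surface is not given in advance.

\begin{theorem}\label{stein}
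Let $X$ be a complete holomorphic vector field on a connected Stein surface $M$.
\begin{enumerate}
\item[(i)] If $X$ has a zero of Poincar\'e type, there is a biholomorphism $M\to\C^2$ taking $X$ to the form $2)$ or $3)$.
\item[(ii)] If $X$ has a hyperbolic trajectory, there is a biholomorphism of $M$ onto $\C^2$ or $\C^\ast\times\C$ taking $X$ to the form $2)$, with $\mu/\lambda\notin\R$.
\item[(iii)] If $X$ has a parabolic trajectory and $H^2(M,\Z)=0$, there is a biholomorphism $M\to\C^2$ taking $X$ to the form $3)$, with $m\geq1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{basins}
If the time-one map of a complete holomorphic vector field on a connected Stein surface $M$ has an attracting periodic point, then $M\simeq\C^2$, the point is fixed, and its basin is all of $M$.
\end{corollary}

Thus an automorphism of $\C^2$ having a Fatou--Bieberbach domain as an attracting basin is never the time-one map of a flow; compare \cite{BF}. This includes real one-parameter groups, because on $\C^2$ completeness in real time implies completeness \cite{Forstneric}.

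Irrational saddles are a true exception to Theorem~\ref{main}: in \S5.2 we obtain complete fields with such a zero which are not in Suzuki's list. We do not decide whether a complete field on $\C^2$ can have two irrational saddles. By Corollary~\ref{zeros}, this is all that remains of the question of the number of isolated zeros. Nor do our results say anything about flows with no zeros and no trajectories of type $\C^\ast$.

\subsection{About the theorems and their proof}
For (i) and (ii) of Theorem~\ref{stein} (\S3), we consider the basin $\Omega$, where $X$ is in normal form, and a small flow box around a boundary point of $\Omega$. The box is injective, so its intersection with $\Omega$ cannot have more volume than the model allows. For the natural volume of the model this bound grows at most quadratically, which is just what a length--area argument of Ahlfors type requires. The outcome is a circle in $\Omega$ that surrounds the boundary point in a transversal. The maximum principle then pulls that point into $\Omega$.

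For (iii) (\S4) we saturate the Leau--Fatou petals of the holonomy. The transition functions between the open sets so obtained continue the horn maps of \'Ecalle and Voronin, together with a time component of the kind studied in \cite{Teyssier}. Completeness forces these functions to be defined almost everywhere, and then to be trivial. In this way the normal form $3)$ is rebuilt from one trajectory.

\begin{example}
For $X=x\dx+(x+y)\dy$ the trajectory $\{x=0,\,y\neq0\}$ is parabolic. On $\{x\neq0\}$ the functions $Z=xe^{-y/x}$ and $t=y/x$ are coordinates with values in $\C^\ast\times\C$, and $X=\partial/\partial t$. These are the coordinates that we recover in \S4.
\end{example}

\begin{example}
Both the Stein property and the topology matter. On $\PP^2$ the field $x\dx+iy\dy$ has three zeros of Poincar\'e type. On the Stein surface $\{xy=z^2-1\}\subset\C^3$ the field $x\dx-y\dy$ has two isolated zeros with $\mu/\lambda=-1$.
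\end{example}

\section{Some properties of $X$ and two lemmas}

\noindent We write $\D_r=\{|w|<r\}$ and $\D=\D_1$. A \emph{disc} in $M$ is a holomorphic map $\delta$ from a neighborhood of $\overline\D$ to $M$. Its center is $\delta(0)$ and its boundary is $\delta(\partial\D)$. A set is \emph{invariant} if it is preserved by every $\varphi_t$, $t\in\C$. Multiplying $X$ by a nonzero constant does not affect any of our statements.

\subsection{Properties}

\begin{property}\label{sections}
\emph{Sections and holonomy.} Let $X(z)\neq0$. A \emph{section} at $z$ is a holomorphic map $\sigma:\D\to M$ with $\sigma(0)=z$ such that, for some $\epsilon\in(0,1)$, the \emph{flow box}
$$\Psi:\D\times\D_\epsilon\to M,\qquad \Psi(w,s)=\varphi_s(\sigma(w)),$$
is a biholomorphism onto an open set. There are sections with image in any given neighborhood of $z$.

If $z$ lies on a trajectory of period $\tau$, the implicit function theorem gives germs $h$ and $T$ with $h(0)=0$, $T(0)=\tau$ and
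\begin{equation}\label{holonomy}
\varphi_{T(w)}(\sigma(w))=\sigma(h(w)).
\end{equation}
The germ $h$ is the holonomy, and $h'(0)=q$. By the same theorem, for each $l\in\Z$, the solutions $(w,w',s)$ of $\varphi_s(\sigma(w))=\sigma(w')$ which are close to $(0,0,l\tau)$ satisfy $w'=h^l(w)$.
\end{property}

\begin{property}\label{closure}
\emph{If $C$ is of type $\C^\ast$ and its holonomy is not the identity, then $\overline C$ is an analytic curve and $\overline C\setminus C\subset\Zero(X)$.} This is a special case of \cite{Suzuki3}. Indeed, the fixed set $A$ of $\varphi_\tau$ is an invariant analytic set different from $M$. In a flow box it is the product of a discrete set and $\D_\epsilon$. Hence $C$ is a connected component of the smooth curve $A\setminus\Zero(X)$, and $\overline C$ is an irreducible component of $A$.
\end{property}

\subsection{Two lemmas}
Let us say that an invariant open set $\Omega$ \emph{encircles its boundary} if every $z\in\partial\Omega$ with $X(z)\neq0$ is the center of a disc whose boundary lies in $\Omega$.

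\begin{lemma}\label{fill}
Let $\Omega\neq\emptyset$ be an invariant open set which encircles its boundary. Let $A\subset\Omega$ be a closed analytic subset of $M$. Suppose that the iterates of some $F=\varphi_{t_0}$ converge, locally uniformly on $\Omega$, to a map with values in $A$. Then $\Omega=M$.
\end{lemma}

\begin{proof}
Embed $M$ as a closed submanifold of some $\C^N$, so that $A$ is the common zero set of a family of entire functions. Let $\delta$ be a disc with boundary in $\Omega$. The maps $F^n\circ\delta$ converge uniformly on $\partial\D$, and so on $\overline\D$ by the maximum principle. The limit sends $\partial\D$ into $A$, hence it sends $\overline\D$ into $A$. Thus $F^n(\delta(0))\in\Omega$ for large $n$, and $\delta(0)\in\Omega$.

It follows that $\Omega$ has no boundary point in the connected set $M\setminus\Zero(X)$, and therefore contains it. Finally, each zero of $X$ is the center of a disc whose boundary misses $\Zero(X)$.
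\end{proof}

\begin{lemma}\label{area}
Let $W\subset\D$ be an open set with $0\in\overline W$. Suppose that for every large $R$ there is a $C^1$ function $u_R:W\to\R$ such that
\begin{enumerate}
\item[(1)] $\{u_R\leq\log R\}$ is closed in $\D$;
\item[(2)] $\max_Ku_R=o(\log R)$ as $R\to\infty$, for each compact $K\subset W$;
\item[(3)] the integral of $|\nabla u_R|^2$ over $\D_{1/2}\cap\{u_R<\log R\}$ is $O(\log R)$.
\end{enumerate}
Then $W$ contains a circle centered at $0$.
\end{lemma}

\begin{proof}
The set $W$ contains a radial segment $K=\{re^{i\beta}:r_1\leq r\leq r_2\}$ with $0<r_1<r_2<1/2$. Suppose that no circle $|w|=r$ with $r_1\leq r\leq r_2$ lies in $W$. Let $R$ be so large that $u_R\leq\frac12\log R$ on $K$. By (1), each of these circles contains an arc of $\{u_R<\log R\}$ that starts on $K$ and along which $u_R$ rises to $\log R$. Its length is at most $\pi$, so the integral of $|\nabla u_R|^2$ along it is at least $(\log R)^2/4\pi$. Integrating in $r$ we contradict (3).
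\end{proof}

\section{Zeros of Poincar\'e type and hyperbolic trajectories}

\noindent In this section $c,c_1,c_2,\dots$ are positive constants independent of $R$, and integrals over subsets of $\D$ are taken with respect to area unless a form is displayed. We fix a smooth function $\chi:\D\to[0,1]$ with compact support which equals $1$ on $\D_{1/2}$.

\subsection{Non-real quotient}

\begin{proposition}\label{nonreal}
Let $\Omega\subset M$ be an invariant open set with coordinates $(x,y):\Omega\simeq\C^\ast\times\C$ in which
$$X=x\dx+\lambda y\dy,\qquad\lambda\notin\R.$$
Then $\Omega$ encircles its boundary.
\end{proposition}

\begin{proof}
On $\Omega^\ast=\Omega\setminus\{y=0\}$ define a complex valued function $g$ by $\re g=\log|x|$ and $\re(\lambda g)=\log|y|$. Explicitly,
$$g=\frac{\log|y|-\bar\lambda\log|x|}{i\im\lambda},\qquad\text{so that}\qquad
\bar\partial g=\frac{\bar\vartheta}{2i\im\lambda},\quad\vartheta=\frac{dy}y-\lambda\frac{dx}x.$$
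The map $g:\Omega^\ast\to\C$ is proper, and $g\circ\varphi_t=g+t$. For the measure $\nu=|dx\wedge dy/xy|^2$ we have $\nu(\{|g|\leq R\})=cR^2$.

Let $z\in\partial\Omega$ with $X(z)\neq0$. The trajectory $C=\{y=0\}$ has multiplier $e^{2\pi i\lambda}\neq1$, so $z\notin\overline C$ by Property~\ref{closure}. Choose a section $\sigma$ at $z$ which avoids $\overline C$ and the two compact sets
$$\{|g|\leq1\}\qquad\text{and}\qquad\{|x|=1,\ |y|\leq1\}.$$
Let $W=\sigma^{-1}(\Omega)$. As $\Omega$ is invariant, $0\in\overline W$. We regard $g$ as a function on $W$. There $|g|>1$, and the sets $\{|g|\leq R\}$ are closed in $\D$. Moreover $g$ omits the ray $\{\re g=0,\ \re(\lambda g)\leq0\}$. Hence it has a smooth logarithm
$$L=u+iv,\qquad u=\log|g|>0,\qquad v\ \text{bounded}.$$

\emph{The volume bound.} On $W\times\D_\epsilon$ we have $\Psi^\ast(dx\wedge dy/xy)=ds\wedge\sigma^\ast\vartheta$. Thus the density of $\Psi^\ast\nu$ is a constant multiple of $|g_{\bar w}|^2$. Since $\Psi$ is injective and $g\circ\Psi=g(w)+s$,
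$$\int_{\{|g|\leq R\}}|g_{\bar w}|^2\leq c_1(R+1)^2.$$
Now $L_{\bar w}=g_{\bar w}/g$, and summing over the sets $\{2^k\leq|g|\leq2^{k+1}\}$ we get
\begin{equation}\label{dbar}
\int_{\{|g|\leq2R\}}|L_{\bar w}|^2\leq c_2\log R,\qquad R\geq2.
\end{equation}

\emph{The energy bound.} Let $J=|L_w|^2-|L_{\bar w}|^2$ be the Jacobian of $(u,v)$. Then
\begin{equation}\label{jac}
|\nabla u|^2\leq|\nabla u|^2+|\nabla v|^2=4|L_{\bar w}|^2+2J.
\end{equation}
Take a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,\log R]$ and to $0$ on $[\log2R,\infty)$, and put $I=\int_W\chi^2\psi(u)|\nabla u|^2$. The function $\chi^2\psi(u)$ has compact support in $W$, so $I<\infty$. Applying Stokes' theorem to $\chi^2\psi(u)\,v\,du$, and using that $v$ is bounded,
$$\int_W\chi^2\psi(u)J=\int_W2\chi\,\psi(u)\,v\;d\chi\wedge du\leq c_3\sqrt I.$$
Together with \eqref{dbar} and \eqref{jac} this gives $I\leq4c_2\log R+2c_3\sqrt I$, that is, $I=O(\log R)$. By Lemma~\ref{area} with $u_R=u$, the set $W$ contains a circle $|w|=r$. The required disc is $w\mapsto\sigma(rw)$.
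\end{proof}

\subsection{Positive quotient}

\begin{proposition}\label{real}
Let $\Omega\subset M$ be an invariant open set with coordinates $(x,y):\Omega\simeq\C^2$ in which
$$X=x\dx+(\alpha y+\kappa x^m)\dy,\qquad\alpha\geq1,$$
where either $\kappa=0$, or $\kappa=1$ and $\alpha=m$ is an integer. Then $\Omega$ encircles its boundary.
\end{proposition}

\begin{proof}
Let $z\in\partial\Omega$ with $X(z)\neq0$. Choose a section $\sigma$ at $z$ which avoids the compact set $\{|x|^{2\alpha}+|y|^2\leq e\}$, and let $W=\sigma^{-1}(\Omega)$. Again $0\in\overline W$.

Given $R\geq8$, we replace the coordinate $x$ by $Rx$. This turns $\kappa$ into a number $\kappa_R\in[0,1/R]$. In the new coordinates put
$$N=|x|^{2\alpha}+|y|^2,\qquad v=\log N,\qquad\nu=|x|^{2\alpha-2}N^{-2}\,|dx\wedge dy|^2.$$
As $\alpha\geq1$, the function $v$ is $C^2$ off the origin. The maps $(x,y)\mapsto(e^tx,e^{\alpha t}y)$ preserve $\nu$ and translate $v$, so $\nu(\{a\leq v\leq b\})=c(b-a)$. We regard $x,y,N,v$ also as functions on $W$. There $v>1$, and the set $\{v\leq R\}$ is closed in $\D$. On each compact subset of $W$ we have $v=O(\log R)$. Hence $u_R=\log v$ satisfies (1) and (2) of Lemma~\ref{area}, and it remains to check (3).

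\emph{The volume bound.} The flow is $\varphi_s(x,y)=(e^sx,e^{\alpha s}(y+\kappa_Rsx^m))$. For $|s|\leq1$ it changes $N$ and $\nu$ by factors bounded above and below independently of $R$. Therefore $|v\circ\Psi-v|\leq c_1$ on $W\times\D_\epsilon$, and the density of $\Psi^\ast\nu$ is at least $c_2\,j(w)$, where
$$j=|x|^{2\alpha-2}N^{-2}\,|xy'-(\alpha y+\kappa_Rx^m)x'|^2 .$$
Since $\Psi$ is injective, the integral of $j$ over $\{k\leq v\leq k+1\}$ is bounded independently of $k$ and $R$. Thus
\begin{equation}\label{jbound}
\int_{\{v<R\}}\frac jv\leq c_3\log R.
\end{equation}

\emph{The Laplacian.} On $W$ one computes
$$\Delta v=4|x|^{2\alpha-2}N^{-2}|xy'-\alpha yx'|^2\geq0.$$
If $\kappa=0$, then $\Delta v=4j$. If $\kappa=1$, put $P=x^m$. By Lagrange's identity $4(|P'|^2+|y'|^2)/N=|\nabla v|^2+\Delta v$, and so
$$\Delta v\leq8j+8R^{-2}\,\frac{|P|^2|P'|^2}{N^2}\leq8j+2R^{-2}(|\nabla v|^2+\Delta v).$$
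In both cases $\Delta v\leq16j+4R^{-2}|\nabla v|^2$. Consequently
\begin{equation}\label{lap}
\frac{\Delta v}v\leq16\,\frac jv+\frac12|\nabla u_R|^2\qquad\text{on }\{v<R\}.
\end{equation}

\emph{The energy bound.} The function $\phi=\chi^2\max(1/v-1/R,0)$ is Lipschitz and has compact support in $W$. Hence $\int\nabla\phi\cdot\nabla v=-\int\phi\,\Delta v$, which says that
$$I:=\int_{\{v<R\}}\chi^2|\nabla u_R|^2=\int_W\phi\,\Delta v+\int_{\{v<R\}}2\chi\Big(\frac1v-\frac1R\Big)\nabla\chi\cdot\nabla v.$$
By \eqref{jbound}, \eqref{lap} and the Cauchy--Schwarz inequality, $I\leq16c_3\log R+I/2+c_4\sqrt I$. As $I$ is finite, $I=O(\log R)$, and Lemma~\ref{area} gives the disc.
\end{proof}

\subsection{Proof of (i) of Theorem~\ref{stein}}
Let $p$ be a zero of Poincar\'e type. We use the Poincar\'e--Dulac theorem \cite[\S5]{IY}. After multiplying $X$ by a constant, there is a germ of biholomorphism $\Phi:(\C^2,0)\to(M,p)$ taking to $X$ one of the fields $X_0$ which appear in Propositions~\ref{nonreal} and~\ref{real}. Let $\varphi^0$ be the flow of $X_0$ on $\C^2$. Choose $t_0\in\C$ such that $\varphi^0_{st_0}\to0$ locally uniformly as $s\to+\infty$.

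The formula $\Phi=\varphi_{-st_0}\circ\Phi\circ\varphi^0_{st_0}$, for large $s>0$, extends $\Phi$ to an injective holomorphic map $\C^2\to M$ which takes $X_0$ to $X$. Its image $\Omega$ is open and invariant, and on it the iterates of $\varphi_{t_0}$ converge locally uniformly to $p$.

If the quotient of the eigenvalues is real, $\Omega$ encircles its boundary by Proposition~\ref{real}. Otherwise the same follows from Proposition~\ref{nonreal}, applied to the dense subset $\Phi(\C^\ast\times\C)$ of $\Omega$. By Lemma~\ref{fill} with $A=\{p\}$, we get $\Omega=M$. \qed

\subsection{Proof of (ii) of Theorem~\ref{stein}}
Let $C$ be hyperbolic. We may assume that its period is $2\pi i$ and that $q=e^{2\pi i\lambda}$ satisfies $|q|<1$. Then $\lambda\notin\R$. Put $F=\varphi_{2\pi i}$. We distinguish two cases.

\smallskip
{\bf 1.-} \emph{There is a point $p\in\overline C\setminus C$.} By Property~\ref{closure}, $p$ is a zero of $X$. It is a non-isolated fixed point of $F$, so $1$ is an eigenvalue of $DF(p)=\exp(2\pi iDX(p))$. By continuity $\det DF(p)=q$. Hence $DX(p)$ has eigenvalues $\lambda_1\in\Z$ and $\lambda_2\notin\R$.

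As $DF(p)-\mathrm{Id}$ has rank one, the curve $\overline C$ is smooth at $p$ and tangent to the eigenspace of $\lambda_1$. If $\lambda_1=0$, the restriction of $X$ to $\overline C$ would be $(a\xi^k+\cdots)\,\partial/\partial\xi$ with $a\neq0$ and $k\geq2$. Then $F$ would act on $\overline C$ as $\xi+2\pi ia\xi^k+\cdots$, which is not the identity. So $\lambda_1\neq0$ and $\lambda_2/\lambda_1\notin\R$, and (i) gives the result.

\smallskip
{\bf 2.-} \emph{$C$ is closed.} By Koenigs' theorem we may assume that $h(w)=qw$ in \eqref{holonomy}. Write $T(w)=2\pi i+\sum_{k\geq1}a_kw^k$ and put $b(w)=\sum_{k\geq1}a_kw^k/(1-q^k)$. Replacing $\sigma(w)$ by $\varphi_{b(w)}(\sigma(w))$ we obtain
$$F(\sigma(w))=\sigma(qw),$$
and this equation extends $\sigma$ to $\C$. The formula
$$\Phi(e^t,e^{\lambda t}w)=\varphi_t(\sigma(w))$$
then defines a holomorphic map $\Phi:\C^\ast\times\C\to M$. It takes $x\dx+\lambda y\dy$ to $X$, and $F(\Phi(x,y))=\Phi(x,qy)$. It is a local biholomorphism along $\{y=0\}$, hence everywhere, and it maps $\{y=0\}$ bijectively onto $C$.

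If $\Phi(x,y)=\Phi(x',y')$, then $\Phi(x,q^ny)=\Phi(x',q^ny')$ for all $n$. Letting $n\to\infty$ gives $x=x'$, and local injectivity at $(x,0)$ gives $y=y'$. So $\Phi$ is injective. Its image $\Omega$ encircles its boundary by Proposition~\ref{nonreal}, and Lemma~\ref{fill} with $A=C$ shows that $\Omega=M$. \qed

\section{Parabolic trajectories}

\noindent Here we prove (iii) of Theorem~\ref{stein}. Let $C$ be a parabolic trajectory of period $\tau$, with holonomy $h_0$ and multiplier $q$ of order $n$. We normalize $X$ so that $n\tau=1$. By Property~\ref{closure} there is a section $\sigma$ at a point of $C$ with $\sigma(w)\notin\overline C$ for $w\neq0$. From now on $h$ denotes $h_0^n$, and $T$ is the corresponding time. Thus \eqref{holonomy} holds with
$$h(w)=w+aw^{k+1}+\cdots,\qquad a\neq0,\quad k\geq1,\qquad T(0)=1.$$

We use the Leau--Fatou theorem in the following form (\emph{see} \cite[\S10]{Milnor} and \cite[\S21]{IY}). Inside any neighborhood of $0$ there are \emph{petals} $P_j$, $j\in\Z/2k\Z$, alternately attracting and repelling, with these properties.
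\begin{enumerate}
\item[(P1)] Their union is a punctured neighborhood of $0$, and two different petals of the same kind are disjoint.
\item[(P2)] A Fatou coordinate $\zeta_j$ maps $P_j$ biholomorphically onto a sector $S_j$ and conjugates $h$ to $\zeta\mapsto\zeta+1$. The sector is a translate of $\{|\arg\zeta|<3\pi/4\}$ if $P_j$ is attracting, and of the opposite sector otherwise.
\item[(P3)] In $P_j$ one has $\zeta_j\to\infty$ exactly when $w\to0$, and then $\zeta_j\sim-1/(kaw^k)$ and $\zeta_j'\sim1/(aw^{k+1})$. For $w,w'\in P_j$, the quotient $h^l(w')/h^l(w)$ tends to $1$ as $l\to+\infty$ (as $l\to-\infty$ if $P_j$ is repelling).
\item[(P4)] For large $A$, one of the half-strips $\{0\leq\re\zeta_j\leq1,\ \pm\im\zeta_j\geq A\}$ lies in $P_{j-1}$ and the other lies in $P_{j+1}$.
\end{enumerate}
We remain free to add a constant to each $\zeta_j$.

\subsection{The saturated petals}
In the coordinate $\zeta=\zeta_j$ we have $T\to1$ as $\zeta\to\infty$, and $T'(\zeta)=O((1+|\zeta|)^{-1-1/k})$. Let $b_j$ be a primitive on $S_j$ of
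$$1-\sum_{l\geq0}T'(\zeta+l)\qquad\text{or}\qquad1+\sum_{l\geq1}T'(\zeta-l),$$
according to whether $P_j$ is attracting or repelling. Then
\begin{equation}\label{time}
b_j(\zeta+1)-b_j(\zeta)=T(\zeta),\qquad\text{and}\quad b_j'\to1,\quad b_j\sim\zeta\quad\text{as }\zeta\to\infty.
\end{equation}
Indeed, the two sides of the first equation have the same derivative and the same limit at infinity. Let $\Omega_j$ be the union of the trajectories through $\sigma(P_j)$. It is an invariant open set disjoint from $\overline C$.

\begin{lemma}\label{petal}
The formulas
$$Z_j(\varphi_s(\sigma(w)))=e^{2\pi i\zeta_j(w)},\qquad t_j(\varphi_s(\sigma(w)))=b_j(\zeta_j(w))+s$$
define a biholomorphism $(Z_j,t_j):\Omega_j\to\C^\ast\times\C$ which takes $X$ to $\partial/\partial t_j$.
\end{lemma}

\begin{proof}
Let $P_j$ be attracting; in the other case one iterates $h^{-1}$. Take $w,w'\in P_j$ with Fatou coordinates $\zeta,\zeta'$. We have to show that $\varphi_s(\sigma(w))=\sigma(w')$ if and only if
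$$\zeta'-\zeta\in\Z\qquad\text{and}\qquad s=b_j(\zeta')-b_j(\zeta).$$
These conditions are sufficient by \eqref{holonomy} and \eqref{time}.

Conversely, suppose that $\varphi_s(\sigma(w))=\sigma(w')$. Then $\varphi_{s_l}(\sigma(h^lw))=\sigma(h^lw')$ for all $l\geq0$, where
$$s_l=s+[b_j(\zeta'+l)-b_j(\zeta')]-[b_j(\zeta+l)-b_j(\zeta)].$$
Since $b_j'\to1$, these numbers converge to $s_\infty=s+\zeta'-\zeta-b_j(\zeta')+b_j(\zeta)$. In the limit $\varphi_{s_\infty}$ fixes $\sigma(0)$, so $s_\infty=r\tau$ with $r\in\Z$. By Property~\ref{sections}, $h^lw'=h_0^r(h^lw)$ for large $l$, and (P3) gives $q^r=1$. Hence $r/n$ is an integer and $\zeta'-\zeta=r/n=s_\infty$. Both conditions follow.
\end{proof}

\begin{lemma}\label{mobius}
For all $i,j$ there is a closed polar set $E\subset\C^\ast$ such that $\Omega_i\cap\Omega_j=\{Z_i\notin E\}$. On this connected set
$$Z_j=\psi(Z_i),\qquad t_j=t_i+\theta(Z_i),$$
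where $\psi$ is a M\"obius transformation and $\theta$ is holomorphic on $\C^\ast\setminus E$. Moreover $\bigcap_j\Omega_j\neq\emptyset$.
\end{lemma}

\begin{proof}
Suppose first that $\Omega_i\cap\Omega_j\neq\emptyset$. By invariance this set is $\{Z_i\in U\}$ for an open $U\subset\C^\ast$. The change of coordinates has the stated form, with $\psi:U\to\C^\ast$ holomorphic and injective and $\theta$ holomorphic on $U$. We note that
\begin{equation}\label{hausdorff}
\begin{gathered}
\text{if $z_l\in U$ tends to $z\in\C^\ast\setminus U$ and $\psi(z_l)$ converges in $\C^\ast$,}\\
\text{then $\theta(z_l)\to\infty$.}
\end{gathered}
\end{equation}
Otherwise a subsequence of the points $(z_l,0)$ of $\Omega_i$ would converge both to $(z,0)\notin\Omega_j$ and to a point of $\Omega_j$.

Let $U_0$ be a component of $U$, and assume that $\PP^1\setminus U_0$ is not polar. Then $U_0$ has a Green function, and so does $\psi(U_0)$. Let $\pi:\D\to U_0$ be the universal covering. The functions $\pi$ and $\psi\circ\pi$ omit sets of positive capacity, so they are of bounded characteristic by the theorem of Nevanlinna and Frostman \cite{Nevanlinna}. Hence both have finite and nonzero nontangential limits almost everywhere on $\partial\D$. Since $\pi$ is a covering, its limits lie in $\partial U_0$, and therefore outside $U$. By \eqref{hausdorff}, $\theta\circ\pi$ has nontangential limit $\infty$ almost everywhere. This contradicts the uniqueness theorem of Lusin and Privalov \cite[Chapter 8]{CL}.

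So the complement of $U_0$ is polar, and in particular $U=U_0$. Being injective, $\psi$ omits an open set near each point of $\PP^1\setminus U$. Closed polar sets are removable for bounded holomorphic functions, so $\psi$ extends to a rational function. This function is injective on a dense open set, hence of degree one.

By (P4) all this applies to consecutive indices, and it shows that $\Omega_j\cap\Omega_{j+1}$ is dense in both $\Omega_j$ and $\Omega_{j+1}$. Thus the open sets $\Omega_j$ have the same closure, and their intersection is not empty. The lemma therefore holds for every pair.
\end{proof}

\subsection{Global coordinates}
Put $\Omega=\bigcup_j\Omega_j$ and fix a point $z_0\in\bigcap_j\Omega_j$. The next lemma is the only place where the topology of $M$ is used.

\begin{lemma}\label{first}
After adding constants to the $\zeta_j$, the functions $Z_j$ are restrictions of one function $Z:\Omega\to\C^\ast$. The winding number $\nu$ of $Z\circ\sigma$ around $w=0$ is $\pm1$.
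\end{lemma}

\begin{proof}
As $M$ is Stein and $H^2(M,\Z)=0$, the curve $\overline C$ is the divisor of some $f\in\mathcal O(M)$. The function $f\circ\sigma$ has a simple zero at $0$. On $\Omega_j\simeq\C^\ast\times\C$ we can write
$$f=Z_j^{d_j}e^{g_j},\qquad d_j\in\Z,\quad g_j\in\mathcal O(\Omega_j).$$
Each point of $\PP^1$ is the center of arbitrarily small circles that miss the polar set $E$ of Lemma~\ref{mobius}. Integrating $df/f$ over lifts of these circles to $\Omega_i\cap\Omega_j$, we see that the rational functions $z^{d_i}$ and $\psi(z)^{d_j}$ have the same divisor. Hence either all the $d_j$ vanish or none does.

In the first case we can normalize the logarithms $g_j$ so that they agree at $z_0$. They then agree on the connected sets $\Omega_i\cap\Omega_j$, and $f$ has a logarithm on $\Omega$. This is impossible, because $\Omega$ contains the image under $\sigma$ of a punctured neighborhood of $0$.

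In the second case $d_i/d_j=\pm1$, and $\psi(z)$ is a constant times $z^{d_i/d_j}$. On the half-strip of (P4) common to two consecutive petals, (P3) shows that $Z_j$ and $Z_{j+1}$ both tend to $0$ or both tend to $\infty$. So all the $d_j$ are equal to one integer $d$, and every quotient $Z_j/Z_i$ is constant. We translate the $\zeta_j$ so that the $Z_j$ agree at $z_0$, and they define $Z$. As before, the $g_j$ can be chosen to define one function $g$. Then $f=Z^de^g$ on $\Omega$, and $1=d\nu$.
\end{proof}

\begin{lemma}\label{second}
All the $\Omega_j$ are equal to $\Omega$, and all the differences $t_j-t_i$ are constant.
\end{lemma}

\begin{proof}
Write $t_j=t_i+\theta(Z)$ as in Lemma~\ref{mobius}, where now $\psi$ is the identity. By \eqref{hausdorff}, $\theta$ tends to $\infty$ at each point of $E$. So $1/\theta$ extends holomorphically across $E$, and $\theta$ is meromorphic on $\C^\ast$ with $E$ as its set of poles.

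\smallskip
{\bf 1.-} \emph{There are no poles.} Suppose that $e^{2\pi i\zeta_\ast}\in E$. Let $l\to+\infty$ through the integers if $P_j$ is attracting, and $l\to-\infty$ otherwise. Near $\zeta_\ast$ the functions
$$\frac1{\theta(e^{2\pi i\zeta})}-\frac1{b_j(\zeta+l)}$$
converge uniformly to their first term, which has an isolated zero at $\zeta_\ast$. By Hurwitz's theorem they have zeros $\xi_l\to\zeta_\ast$, and $\xi_l\neq\zeta_\ast$. Let $w_l\in P_j$ be the point with Fatou coordinate $\xi_l+l$. At $\sigma(w_l)$ we have $Z=e^{2\pi i\xi_l}$ and $t_j=\theta(Z)$, that is, $t_i=0$. So $\sigma(w_l)$ converges to a point of $\Omega_i$. But $w_l\to0$ and $\sigma(0)\in C$, a contradiction. Hence $E=\emptyset$ for every pair $i,j$, and all the $\Omega_j$ coincide.

\smallskip
{\bf 2.-} \emph{Petals of the same kind.} Let $P_i\neq P_j$ be attracting; the repelling case is symmetric. Take a half-plane $H=\{\re\zeta>A\}$, $A>1$, whose closure lies in $S_i\cap S_j$. For $\zeta\in H$, the points $\sigma(\zeta_i^{-1}(\zeta))$ and $\sigma(\zeta_j^{-1}(\zeta))$ are distinct and have the same value of $Z$. The flow box is injective, so their coordinates $t_j$ differ by at least $\epsilon$:
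$$|\theta(e^{2\pi i\zeta})+b_i(\zeta)-b_j(\zeta)|\geq\epsilon,\qquad\zeta\in H.$$
Also $(b_i-b_j)/\zeta$ is bounded on $H$, by \eqref{time}. It follows that $B(\zeta)=\theta(e^{2\pi i\zeta})$ is a quotient of two bounded holomorphic functions on $H$. For $\zeta_\ast\in H$, the function $B-B(\zeta_\ast)$ vanishes on $\zeta_\ast+\N$. This sequence violates the Blaschke condition in $H$, because $\sum1/l$ diverges. So $B$ is constant, and so is $\theta$.

\smallskip
{\bf 3.-} \emph{Petals of different kinds.} Let $P_i$ be attracting and $P_j$ repelling. By 2.-, both $t_{i-1}-t_i$ and $t_{i+1}-t_i$ differ from $\theta(Z)$ by constants. Evaluating them on the two half-strips of (P4), and using \eqref{time} and (P3), we get $\theta(z)=O(|\log|z||)$ as $z\to0$ and as $z\to\infty$. Since $\theta$ is holomorphic on $\C^\ast$, it is constant.
\end{proof}

\subsection{Proof of (iii) of Theorem~\ref{stein}}
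Let $t$ be one of the $t_j$. Then $(Z,t):\Omega\to\C^\ast\times\C$ is a biholomorphism, and $X=\partial/\partial t$. By \eqref{time}, (P3) and Lemma~\ref{second}, the function $t\circ\sigma$ has a pole of order $k$ at $0$. We change the coordinate $w$ near $0$ so that
$$t(\sigma(w))=w^{-k}.$$
On each petal $d\log(Z\circ\sigma)=2\pi i\,d\zeta_j$, and $d\zeta_j/d(t\circ\sigma)\to1$ as $w\to0$. Therefore
$$Z(\sigma(w))=w^\nu e^{Q(1/w)}\rho(w),$$
where $\rho$ is holomorphic with $\rho(0)\neq0$, and $Q$ is a polynomial of degree $k$ with leading coefficient $2\pi i$ and $Q(0)=0$.

Let $\omega\neq1$ be a $k$-th root of unity. For $w\neq0$, the points $\sigma(w)$ and $\sigma(\omega w)$ are distinct and have the same value of $t$. Hence $Z(\sigma(\omega w))/Z(\sigma(w))$ omits the values $0$, $1$ and $\infty$. By Picard's theorem it has no essential singularity at $0$, so $Q(1/\omega w)=Q(1/w)$. We conclude that $Q(1/w)=2\pi iw^{-k}$.

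Put $\lambda=-2\pi i\nu$, and define on $\Omega$
$$x=(Ze^{-2\pi it})^\nu,\qquad y=x^kt.$$
As $\nu=\pm1$, the map $G=(x,y)$ is a biholomorphism from $\Omega$ onto $\C^\ast\times\C$. It takes $X$ to
$$X_0=\lambda x\dx+(\lambda ky+x^k)\dy.$$
In the flow box,
$$x\circ\Psi=w\,\rho(w)^\nu e^{\lambda s},\qquad y\circ\Psi=\rho(w)^{k\nu}e^{k\lambda s}(1+sw^k).$$
So $G$ extends across $w=0$ as a local biholomorphism. Using the flow, it extends to a local biholomorphism of the open set $\Omega\cup C$ onto $\C^2\setminus\{0\}$. This extension is injective on the dense open set $\Omega$, and hence everywhere.

Since $M$ is Stein, Hartogs' theorem extends $G^{-1}$ to a holomorphic map $\Phi:\C^2\to M$. The Jacobian of $\Phi$ does not vanish off the origin, so it does not vanish at all. Thus $X$ has a zero $\Phi(0)$ of Poincar\'e type, near which it is conjugate to $X_0$. By \S3.3 this conjugacy extends to a biholomorphism $\C^2\to M$. \qed

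\section{Vector fields on $\C^2$}

\subsection{Proof of Theorem~\ref{main} and of the corollaries}
Assume (b). If the trajectory is hyperbolic or parabolic, Theorem~\ref{stein} applies. Otherwise its holonomy has finite order. Then, by \eqref{holonomy}, all the trajectories through a neighborhood of one of its points are of type $\C^\ast$. As recalled in \S1.1, $X$ is then in Suzuki's list.

Assume (a), and let $\lambda,\mu$ be the eigenvalues at the zero $p$. By \cite[Lemma 6.1]{Rebelo}, an isolated zero has nonzero eigenvalues, so in every case we may suppose $\lambda\neq0$. If $p$ is of Poincar\'e type we apply Theorem~\ref{stein}. Otherwise $\mu/\lambda$ is a rational number $\leq0$. By the theorem of Briot and Bouquet there is a germ of smooth invariant curve through $p$, tangent to the eigenspace of $\lambda$. On it $X$ is conjugate to $\lambda\xi\,\partial/\partial\xi$. This germ, punctured at $p$, lies in a trajectory $C$ of type $\C^\ast$, and $2\pi i/\lambda=l\tau$ is a multiple of the period of $C$. Letting $z\in C$ tend to $p$, we obtain
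$$q^l=\det D\varphi_{2\pi i/\lambda}(z)=\det D\varphi_{2\pi i/\lambda}(p)=e^{2\pi i\mu/\lambda}.$$
So $q$ is a root of unity, and (b) holds. This proves Theorem~\ref{main}. \qed

\begin{proof}[Proof of Corollary~\ref{zeros}]
A field of the form $1)$ or $5)$ is an entire function times a nowhere vanishing vector field, so it has no isolated zeros. For $2)$, $3)$ and $4)$, only the origin can be an isolated zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{basins}]
Let $p$ be an attracting fixed point of $\varphi_n$, $n\geq1$. The fixed set of $\varphi_n$ is invariant and $p$ is isolated in it, so $X(p)=0$. The eigenvalues of $DX(p)$ have negative real parts, and hence $p$ is of Poincar\'e type. By Theorem~\ref{stein}, $M\simeq\C^2$ and $X$ has the form $2)$ or $3)$ with these eigenvalues. For such a field every orbit of $\varphi_1$ tends to the origin.
\end{proof}

\subsection{Irrational saddles}
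The only fields in Suzuki's list with an irrational saddle are linear. The next proposition therefore shows that the exceptions in (a) and (b) cannot be dropped. Its proof uses approximation by conjugation \cite{AK}, in the Baire category form of \cite{FH}.

\begin{proposition}
There is a complete holomorphic vector field on $\C^2$ with an irrational saddle at which it is not locally linearizable.
\end{proposition}

\begin{proof}
For $\alpha\in[1,2]$ let $L_\alpha=x\dx-\alpha y\dy$. Consider the flows of the fields $H^\ast L_\alpha$, where $H$ is an automorphism of $\C^2$ with $H(0)=0$ and $DH(0)=\mathrm{Id}$. Let $\mathcal A$ be their closure for locally uniform convergence on $\C\times\C^2$. This is a complete metrizable space, and it is preserved by conjugation with such automorphisms $H$. Each element of $\mathcal A$ is the flow of a complete field that vanishes at $0$ with linear part $L_\alpha$, and $\alpha$ depends continuously on the flow. For each rational $r$, the condition $\alpha\neq r$ is open and dense.

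Let $\mathcal U_N\subset\mathcal A$ be the open set of flows with $|\varphi_{is}(z)|>1$ for some $s\in\R$ and some $|z|<1/N$. We claim that it is dense. It suffices to approximate the flow of $H^\ast L_\alpha$ with $\alpha=m/n\in(1,2)$ rational. The monomial $\rho=x^my^n$ is a first integral of $L_\alpha$, so $G_c(x,y)=(e^{c\rho}x,e^{-\alpha c\rho}y)$ is an automorphism tangent to the identity. The flow of $G_c^\ast L_{\alpha+\delta}$ is
$$(x,y)\mapsto(e^{A}x,\,e^{-\alpha A-\delta t}y),\qquad A=t+c\rho\,(1-e^{-n\delta t}).$$
Take $c=\eta/(n\delta)$ and let $\delta\to0$. We find that the flow of $Y_\eta=(1+\eta\rho)L_\alpha$ belongs to $\mathcal A$, and hence so does that of $H^\ast Y_\eta$. In purely imaginary time, the orbit under $Y_\eta$ of any point with $\im(\eta\rho)\neq0$ is unbounded. For $\eta\neq0$ such points accumulate at $0$, so the flow of $H^\ast Y_\eta$ lies in $\mathcal U_N$. Letting $\eta\to0$ proves the claim.

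By Baire's theorem, some flow in $\bigcap_N\mathcal U_N$ has irrational $\alpha$. If its generator were locally linearizable, the origin would have arbitrarily small neighborhoods preserved by all the maps $\varphi_{is}$, $s\in\R$. This contradicts the definition of the sets $\mathcal U_N$.
\end{proof}

\end{document}
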